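# The instanton formula for analytic Toeplitz operators and large spin systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the tunnel splitting between two symmetric wells of an analytic Berezin–Toeplitz operator, in any dimension. Under a condition on the classical symbol, it is a sum over complex instantons, with complete asymptotic expansions and nonzero leading coefficients. We verify the condition for every double well near a generic symmetry-breaking transition, and for biaxial ferromagnets. For the latter we prove that topological quenching survives all small symmetric perturbations. We also prove exponential lower bounds, outside a small set of parameters, throughout the symmetry-broken phase.

## 1. Introduction

Let $\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of a Toeplitz operator $T_N(f)$ whose symbol has two symmetric minima. The main examples are systems of spins of size $N/2$. Physicists compute $\lambda_2-\lambda_1$ from formal path integrals, as a sum over complex trajectories called instantons [GKPS]. Interference between instantons can cancel the splitting. This *topological quenching* was predicted by Garg [G] and observed in the molecular magnet Fe₈ [WS].

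**Previous results.**

- For analytic Toeplitz operators, Deleporte [D1] constructed exponentially accurate WKB quasimodes and deduced $\lambda_2-\lambda_1\le Ce^{-\kappa N}$, with an unspecified $\kappa>0$. His decay estimate is sharp only near the wells. His non-analytic examples [D1, §5.2] suggest that the Hamilton–Jacobi equation might not determine the splitting. Later work, such as [R] in complex dimension one, describes the eigenvalues attached to a single well. To my knowledge, the upper bound of [D1] is the best general result on the splitting.
- Sharp asymptotics are known when a configuration space carries an Agmon or Finsler distance. This covers Schrödinger operators [HS1, Si], weak magnetic fields and Harper's operator [HS2], and a class of difference operators [KR].
- Duraffour and Raymond [DR] treat $a(hD)+hb(x,hD)$ in one dimension. They note that no general sharp result exists when position and momentum are intertwined. Fournais, Guedes Bonthonneau, Morin and Raymond [FGMR] treat a class of planar magnetic wells, by reduction to one degree of freedom.
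- Fefferman, Shapiro and Weinstein [FSW] show that magnetic tunnelling can vanish, and prove lower bounds for generic coupling constants.

**What is new.** Theorem 1 proves the instanton formula on compact Kähler manifolds of any dimension. It needs no configuration space, integrability or sign condition on matrix elements. Theorems 2 and 3 verify its hypothesis in two large classes, and Theorem 4 gives global lower bounds.

The use of exponential weights and complex deformations of phase space comes from Sjöstrand [Sj] and Helffer–Sjöstrand.

## 2. Setting and results

Throughout, $C$ and $\kappa$ denote large and small positive constants.

Let $M$ be a compact connected complex manifold of dimension $d$. Let $L$ be a holomorphic line bundle with a real-analytic metric of positive curvature. For a local holomorphic frame $\mathbf e$, write $|\mathbf e|^2=e^{-\phi}$, $\omega=i\partial\bar\partial\phi$ and $dV=\omega^d/d!$. Let $\Pi$ be the orthogonal projection onto $H^0(M,L^N)$, with kernel $K$, and put $T=T_N(f)=\Pi f\Pi$.

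We view $M$ as the diagonal of $M\times\overline M$. Points are written $\rho=(z,y)$, with holomorphic coordinates $z$ and $w=\bar y$. Near the diagonal, $\omega$ and $dV$ extend holomorphically. So does the metric, as a pairing $\langle\mathbf e(z),\mathbf e'(y)\rangle=e^{-\phi(z,w)}$. Set
$$c_0(z,y)=\log\frac{|\langle\mathbf e(z),\mathbf e'(y)\rangle|}{|\mathbf e(z)|\,|\mathbf e'(y)|}.$$
This is half of Calabi's diastasis, and is comparable to $\operatorname{dist}(z,y)^2$ near the diagonal. Fix $c_*>0$. Put $\mathcal U=\{c_0<c_*\}$, and let $c=c_0$ on $\mathcal U$ and $c=c_*$ elsewhere.

For small $c_*$ we have $\det\phi_{zw}\ne0$ on $\mathcal U$, and the analytic Bergman kernel theorem [D2, RSV] gives
$$|K|\le CN^de^{-Nc}\ \text{ on }M\times M,\qquad K=\Big(\frac N{2\pi}\Big)^de^{N\phi}\Big(\sum_{k\le\eta N}b_kN^{-k}+O(e^{-\kappa N})\Big).\tag{1}$$
The second formula holds in frames, locally uniformly in $\mathcal U$, for small $\eta>0$. The $b_k$ are holomorphic, $b_0=1$ and $|b_k|\le C^{k+1}k!$.

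For spin systems, $M=(\mathbb{CP}^1)^d$ and $K=(\frac{N+1}{2\pi})^d\prod(1+z_jw_j)^N$. There $c_*$ can be arbitrarily large.

A *symbol* is a bounded holomorphic function on $\mathcal U$ that is real on $M$. Symbols carry the supremum norm. Let $\sigma$ be a holomorphic or antiholomorphic involution of $M$ that lifts to an isometry of $L$ of the same type. A *symmetric double well* is a $\sigma$-invariant symbol whose minimum on $M$ is attained at exactly two points $P_-$ and $P_+=\sigma P_-$, both nondegenerate. We always subtract a constant so that $\min_Mf=0$.

Define the holomorphic vector field $H$ by $\iota_H\omega=i\,df$. An *instanton* is an orbit $\gamma:\mathbb R\to\mathcal U$ of $H$ with $\gamma(\pm\infty)=P_\pm$. Fix unit vectors $\ell_\pm\in L_{P_\pm}$. Parallel transport along $\gamma$, for the connection $\nabla\mathbf e=-(\phi_z\cdot dz)\mathbf e$, sends $\ell_-$ to $e^{-\mathcal S}\ell_+$. This defines the *action* $\mathcal S$ modulo $2\pi i$. In a single frame it is $\frac12\int_\gamma(\phi_w\,dw-\phi_z\,dz)$, up to the phases of $\ell_\pm$.

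**Contours.** A *contour* is the graph $\Lambda\subset\mathcal U$ of a bi-Lipschitz homeomorphism $\tau$ of $M$, homotopic to the diagonal in $\mathcal U$, together with continuous real functions $\psi,\psi^*$ such that
$$c(z,y)-\psi(z)-\psi^*(y)\ge\kappa\operatorname{dist}(\tau z,y)^2,\quad\text{with equality on }\Lambda.\tag{2}$$
We call $\psi$ its *weight*. It satisfies $d\psi(z)=d_zc(z,\tau z)$, so it is $C^{1,1}$.

The contour *goes from $P_-$ to $P_+$, with height $S$*, if $\tau$ fixes $P_\pm$ and $0=\psi(P_-)\le\psi\le\psi(P_+)=S$. Such a contour is *subcritical* if $\tau=\mathrm{id}$ near $P_\pm$ and $f|_\Lambda$ vanishes only at $P_\pm$.

**Definition.** A symmetric double well is *calibrated* if some contour from $P_-$ to $P_+$ has the following properties.

- **(C1)** Its weight is a uniform limit of weights of subcritical contours.
- **(C2)** The zero set of $f|_\Lambda$ consists of $P_\pm$ and instantons $\gamma_1,\dots,\gamma_m$, with $m\ge1$.
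- **(C3)** Near some point of each $\gamma_i$, the map $\tau$ is smooth and $\operatorname{Re}f|_\Lambda\ge\kappa\operatorname{dist}(\cdot,\gamma_i)^2$.

This is a purely classical condition. It replaces the assumption of nondegenerate minimal geodesics in [HS1].

**Theorem 1 (instanton formula).** *Let $f_0$ be calibrated, with height $S$. For $\sigma$-invariant symbols $f$ near $f_0$, the $\gamma_i$ continue to instantons of $f$, with actions $\mathcal S_i(f)$, and $\operatorname{Re}\mathcal S_i(f_0)=S$. Uniformly in such $f$, as $N\to\infty$,*
$$\lambda_2-\lambda_1=2|\mathcal T|\,(1+O(e^{-\kappa N})),\qquad \mathcal T=N^{-1/2}\sum_{i=1}^mA_i(f,N)\,e^{-N\mathcal S_i(f)}.$$
*Here $A_i\sim\sum_{k\ge0}A_{i,k}(f)N^{-k}$, and each $A_{i,0}$ is continuous and nonzero.*

**Theorem 2 (symmetry breaking).** *Let $f_*$ be a symbol with a unique global minimum, near which $f_*=x_1^4+x_2^2+\dots+x_{2d}^2$ in some coordinates, not necessarily symplectic. Every symmetric double well $f$ sufficiently close to $f_*$ is calibrated, with one instanton. Hence, for each such fixed $f$,*
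$$\lambda_2-\lambda_1\sim N^{-1/2}e^{-N\operatorname{Re}\mathcal S}\,(B_0+B_1N^{-1}+\cdots),\qquad B_0>0.$$

This is the generic way in which one symmetric minimum splits into two.

Next let $M=(\mathbb{CP}^1)^d$, with spin components
$$(X_j,Y_j,Z_j)=\frac{(z_j+w_j,\ i(z_j-w_j),\ 1-z_jw_j)}{1+z_jw_j}.$$
Their Toeplitz operators are the spin-$N/2$ matrices multiplied by $2/(N+2)$. Let $\sigma$ rotate all spins by $\pi$ about the $Y$ axis. Let $J_{ij}\ge0$ be the symmetric weights of a connected graph, with loops allowed and constant row sum $J>0$. For $|b|<a<1$ put
$$f_0=\sum_{i,j}J_{ij}(1-Z_iZ_j-aX_iX_j-bY_iY_j).$$
The case $d=1$ is the biaxial spin of [G].

**Theorem 3 (topological quenching).** *This $f_0$ is calibrated, with two instantons and height $d\beta$, where $\cosh2\beta=\frac{2-a-b}{a-b}$. Let $f=f_0+g+h\sum_jY_j$, where $g$ is any sufficiently small $\sigma$-invariant symbol and $|h|<h_0$. Here $h_0>0$ is independent of $N$. Then*
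$$\lambda_2-\lambda_1=4N^{-1/2}e^{-N\operatorname{Re}\mathcal S}\Big(|A|\,\big|\cos(N\operatorname{Im}\mathcal S-\arg A)\big|+O(N^{-1})\Big),$$
*where $A=A_{1,0}(f)\neq0$, $\mathcal S=\mathcal S_1(f)$ and $\partial_h\operatorname{Im}\mathcal S\ne0$. Within $o(1/N)$ of each zero of the cosine there is a field $h$ at which $\lambda_1=\lambda_2$ exactly. At $g=h=0$,*
$$|\partial_h\operatorname{Im}\mathcal S|=\frac{\pi d}{4J\sqrt{(a-b)(1-b)}}.$$

**Theorem 4 (the whole broken phase).** *Let $(f_\mu)_{\mu\in I}$ be a real-analytic family of symmetric double wells on any $M$, indexed by an open interval. Suppose one member is calibrated with one instanton, for example by Theorem 2. For each compact $I'\subset I$, all large $N$ and all $R>0$,*
$$\big|\{\mu\in I':\lambda_2-\lambda_1<e^{-RN}\}\big|\le Ce^{-\kappa R},\qquad\#\{\mu\in I':\lambda_1=\lambda_2\}\le CN.$$

Not every double well is calibrated. For example, $1-Z^2$ on the sphere has no instanton, and its splitting is zero.

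## 3. Local analysis on a contour

In §§3–6 we argue along an arbitrary sequence $(f_j,N_j)\to(f_0,\infty)$ of $\sigma$-invariant symbols and integers, and we omit $j$. A quantity that is exponentially small along every such sequence is uniformly exponentially small near $f_0$, by a diagonal argument. Contours refer to $f_0$, and $P_\pm^f$ denote the wells of $f$.

For a sequence of functions or sections, define the upper semicontinuous function
$$[a](z)=\limsup_{j\to\infty,\ z'\to z}N^{-1}\log|a(z')|.$$
We say that $a$ is *negligible at $z$* if $[a](z)<0$. Put $\|u\|_\psi=\sup e^{N\psi}|u|$.

For holomorphic sections $u,v$, the form $f\langle u(z),v(y)\rangle dV$ is holomorphic of top degree. Its integral over $M$ therefore equals its integral over any contour. In particular,
$$Tu(z)=\int_\Lambda K(z,y')f(\rho')u(z')e^{-N\phi(\rho')}dV(\rho').\tag{3}$$
With $f=1$ this formula reproduces $u$. By (1) and (2),
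$$\big|K(z,y')u(z')e^{-N\phi(\rho')}\big|\le CN^d\|u\|_\psi\,e^{-N\psi(z)-\kappa N\operatorname{dist}(z,z')^2}.\tag{4}$$

Call a frame *adapted at $z_0$* if $\Phi=-\log|\mathbf e|-\psi$ and $d\Phi$ vanish at $z_0$. We use $z$ and $\zeta=\phi_z$ as coordinates near $(z_0,\tau z_0)$, and write $f=p(z,\zeta)$. In these coordinates $\Lambda=\{\zeta=2\partial\Phi\}$ and $H=p_\zeta\partial_z-p_z\partial_\zeta$.

**Lemma 1.** *Let the frames $\mathbf e$ converge to a frame adapted at $z_0$. Near $z_0$ there are holomorphic differential operators $P_k=\sum_{|\alpha|\le k}p_{k,\alpha}\partial^\alpha$ with*
$$|p_{k,\alpha}|\le C^{k+1}(k-|\alpha|)!,\qquad\sum_\alpha p_{|\alpha|,\alpha}\zeta^\alpha=p(z,\zeta),$$
*and with the following property. Put $P^\eta=\sum_{k\le\eta N}N^{-k}P_k$. If $u=a\mathbf e^N$ is a global holomorphic section and $\|u\|_\psi\le e^{o(N)}$, then $Tu/\mathbf e^N-P^\eta a$ is negligible at $z_0$ for every small $\eta$.*

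*Proof.* With $\Phi$ taken for the limiting frame, $[a]\le\Phi\le C_0|z-z_0|^2$. By (4) we may restrict (3) to $|z'-z|\le r$.

Write $\phi(z,w')-\phi(z',w')=(z-z')\cdot\zeta$, where $\zeta$ is the mean of $\phi_z(\cdot,w')$ on $[z',z]$. Take $\zeta$ as a variable in place of $w'$. Up to a negligible error,
$$\frac{Tu}{\mathbf e^N}=\Big(\frac N{2\pi}\Big)^d\int e^{N(z-z')\cdot\zeta}\sum_{l\le\eta N,\ \alpha}N^{-l}B_{l,\alpha}(z,z')\zeta^\alpha\,a(z')\prod_k i\,dz'_k\wedge d\zeta_k .$$
Here $|B_{l,\alpha}|\le C^{l+|\alpha|+1}l!$ and $\sum B_{0,\alpha}(z,z)\zeta^\alpha=p$.

In the limit $j\to\infty$, $z\to z_0$, the contour satisfies $\operatorname{Re}(z-z')\cdot\zeta+\Phi(z')\le-\kappa|z-z'|^2$. So do the contour $\zeta=R\,\overline{(z'-z)}$, for $R\gg C_0$, and the linear homotopy between the two. Fix $R$, then take $r$ small. By Stokes' theorem we may use the new contour. We may then discard the terms with $l+|\alpha|>\eta N$.

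For holomorphic $F$, small $\eta$ and $|\alpha|\le\eta N$, orthogonality of monomials gives
$$\Big(\frac{NR}\pi\Big)^d\int_{|x|<r}e^{-NR|x|^2}(R\bar x)^\alpha F(x)\,dx=N^{-|\alpha|}\partial^\alpha F(0)\big(1+O(e^{-NRr^2/4})\big).$$
By Cauchy's inequalities, the errors total at most $e^{N(C_0r^2-Rr^2/4+o(1))}$. The lemma follows with
$$P_ka=\sum_{l+|\alpha|=k}\partial^\alpha_{z'}\big(B_{l,\alpha}(z,z')a(z')\big)\big|_{z'=z}.\qquad\square$$

The $P_k$ are the stationary phase coefficients of (3) at $z'=z$, $\zeta=0$. They depend only on $f$, on $\mathbf e$ and on the branch of $\{\zeta=0\}$, so they patch together. Their bounds are uniform under small changes of $f$ and $\mathbf e$.

Given numbers $E\to0$, call $a$ a *solution at $z_0$* if $(P^\eta-E)a$ is negligible at $z_0$ for every small $\eta$. In the next two lemmas $p$ denotes the limiting symbol.

**Lemma 2.** *Let $a$ be a solution at $z_0$. There is $\ell>0$ such that, for every small closed ball $B$ about $z_0$, the following holds for some $\kappa>0$. Suppose $\theta\in C^1(B)$, $|d\theta|<\ell$, and $[a]-\theta$ has a finite maximum over $B$ at $z_*$. If $|z_*-z_0|<\kappa$ and $[a](z_*)>-\kappa$, then $p(z_*,2\partial\theta(z_*))=0$.*

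*Proof.* Adding a small multiple of $|z-z_*|^2$ to $\theta$ makes the maximum strict. Along a subsequence, $|a|e^{-N\theta}$ is maximal at points $z_j\to z_*$, and $N^{-1}\log|a(z_j)|\to[a](z_*)$.

Put $\zeta=2\partial\theta(z_*)$. The functions $a(z_j+x/N)/a(z_j)$ are locally bounded. Any limit is entire, equals $1$ at $0$, and is bounded by $|e^{\zeta\cdot x}|$. By Liouville's theorem it is $e^{\zeta\cdot x}$. Thus $N^{-|\alpha|}\partial^\alpha a(z_j)/a(z_j)\to\zeta^\alpha$.

Take $\eta/\ell$ small compared with the radius of $B$. For $|\alpha|\le\eta N$, Cauchy's inequality at radius $|\alpha|/(N\ell)$ bounds these quotients by $(C_d\ell)^{|\alpha|}$. For small $\ell$ and $\eta$, dominated convergence gives $P^\eta a(z_j)/a(z_j)\to p(z_*,\zeta)$.

Finally choose $\kappa$ so that $|(P^\eta-E)a|\le e^{-\kappa N}$ on $|z-z_0|<\kappa$ for large $j$. The limit is then zero. $\square$

Taking $\theta=C_0|z-z_0|^2$ gives the following ellipticity statement, for $\|u\|_\psi\le e^{o(N)}$:
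$$[(T-E)u](z_0)<-\psi(z_0)\ \text{ and }\ f_0(z_0,\tau z_0)\ne0\quad\Longrightarrow\quad[u](z_0)<-\psi(z_0).\tag{5}$$

The next lemma is a form of Hanges' propagation theorem (see [Sj]). Its proof adapts Bony's argument for invariant closed sets.

**Lemma 3.** *Suppose $p(z,0)\equiv0$. Let $\Gamma$ be a nonconstant embedded orbit segment of $\nu=p_\zeta(z,0)\partial_z$. If $a$ is a solution at each point of $\Gamma$ and $[a]\le C\operatorname{dist}(\cdot,\Gamma)^2$, then $\mathcal Z=\{z\in\Gamma:[a](z)=0\}$ is open and closed in $\Gamma$.*

*Proof.* It is closed by semicontinuity. Near a point of $\mathcal Z$, take real coordinates $(t,x)$ with $\nu=\partial_t$, $\Gamma=\{x=0\}$ and $[a]\le C|x|^2$. The equation $p(z,2\partial\theta)=0$ implies $|\partial_t\theta|\le C'|d\theta|^2$.

Let $(t_1,0)$ be very close to the given point, at distance $D$ from $\mathcal Z$. Put $\theta=(C+1)|x|^2+\varepsilon(t-t_1)^2$. The maximum of $[a]-\theta$ on a small fixed ball is at least $-\varepsilon D^2$. At a maximum point, therefore,
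$$|x|^2+\varepsilon(t-t_1)^2\le\varepsilon D^2,\qquad[a]\ge-\varepsilon D^2.$$
As $\varepsilon\to0$ these points accumulate only on $\mathcal Z$, so $|t-t_1|\to D$. Lemma 2 gives $2\varepsilon|t-t_1|\le C''\varepsilon D^2$. Hence $2D\le C''D^2$, which forces $D=0$ when $D$ is small. $\square$

## 4. WKB solutions and the lowest doublet

The linearization of $H$ at a well has real nonzero eigenvalues. In coordinates where $\phi=z\cdot w+\cdots$, the quantity $|z|^2-|w|^2$ increases strictly along the linearized flow, because the Hessian of $f$ is positive.

The unstable manifold $W_-$ of $P_-^f$ is therefore locally a holomorphic Lagrangian graph $w=Az+O(z^2)$ with $\|A\|<1$, and $f=0$ on it. The connection is flat on $W_-$. Parallel transport of $\ell_-$ gives a frame $\mathbf e_-$ in which $W_-=\{\zeta=0\}$, with $|\mathbf e_-|\le e^{-\kappa\operatorname{dist}(\cdot,P_-^f)^2}$ near the well. This is the Hamilton–Jacobi solution of [D1].

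Let $\Gamma$ be either $\{P_-\}$, with the contour $M$, or the closure of the $z$-projection of $\gamma_i((-\infty,t_0])$, with the calibrating contour. In the second case, assume for now:

**(G)** The tangent spaces of $W_-$ along $\gamma_i((-\infty,t_0])$ project isomorphically to the $z$ variable.

Since $\Lambda$ is a graph, $\Gamma$ is an embedded arc. Hence $\mathbf e_-$ extends to a neighbourhood of $\Gamma$, for all $f$ near $f_0$. For $f_0$ it is adapted along $\Gamma$, because $\gamma_i\subset\Lambda\cap W_-$. In this frame $P_0=0$ and $P_1=\nu+q$, where $q$ is a function and $\nu$ is the projection of $H|_{W_-}$.

**Lemma 4.** *On a fixed neighbourhood of $\Gamma$, the formal equation*
$$\sum_{m\ge1}N^{-m}(P_m-E_m)\sum_{k\ge0}N^{-k}a_k=0,\qquad a_k(P_-^f)=\delta_{k0},$$
*has a unique holomorphic solution. The function $a_0$ has no zeros, and $|a_k|+|E_k|\le C^{k+1}k!$, uniformly for $f$ near $f_0$.*

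*Proof.* Let $\Theta_t$ be the backward flow of $\nu$. It contracts exponentially near $\Gamma$. For $f_0$ and small $\kappa$, the function $\varrho(z)=\sup_{t\ge0}e^{\kappa t}\operatorname{dist}(\Theta_tz,\Gamma)$ is Lipschitz near $\Gamma$, and $\varrho\circ\Theta_t\le e^{-\kappa t}\varrho$.

Fix a small $\varepsilon$. Let $\|\cdot\|_s$ be the supremum norm on $D_s=\{\varrho<s\varepsilon\}$, for $\frac12\le s\le1$. For $f$ near $f_0$, the function $\varrho$ still decreases at a definite rate where $\varepsilon/4\le\varrho\le\varepsilon$. Thus orbits converge exponentially to $P_-^f$, and
$$\operatorname{dist}(\Theta_tD_s,\partial D_{s'})\ge\kappa\min(s'-s+t,1)\qquad(s<s').$$

Define $\mathcal Rg=\int_0^\infty(g-g(P_-^f))\circ\Theta_t\,dt$. Then $\nu\mathcal Rg=g-g(P_-^f)$ and $\|\mathcal Rg\|_s\le C\|g\|_s$. The first equation gives $E_1=q(P^f_-)$ and $a_0=e^{-\mathcal Rq}$. After conjugating by $a_0$, we may assume $a_0=1$ and $P_1-E_1=\nu$. The remaining equations become
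$$E_{k+1}=\sum_{m=2}^{k+1}(P_ma_{k+1-m})(P_-^f),\qquad a_k=-\sum_{m=2}^{k+1}\mathcal RP_ma_{k+1-m}+\sum_{l=1}^{k-1}E_{l+1}\mathcal Ra_{k-l}.$$

Cauchy's inequalities give $|P_ma|\le(Cm/\operatorname{dist}(\cdot,\partial D_{s'}))^m\|a\|_{s'}$. Integration along the flow gains one power of the distance. For $m\ge2$ we obtain
$$\|\mathcal RP_ma\|_s\le\Big(\frac{C(m-1)}{s'-s}\Big)^{m-1}\|a\|_{s'},\qquad|P_ma(P_-^f)|\le(C(m-1))^{m-1}\|a\|_{1/2}.$$

Put $\alpha_0=1$. Let $\alpha_k$ be the least constant such that $|E_{k+1}|\le\alpha_k(2k)^k$ and $\|a_k\|_s\le\alpha_k(k/(1-s))^k$ for all $s<1$. In the term $\mathcal RP_ma_l$, choose $1-s'=(1-s)l/k$. This gives
$$\alpha_k\le\sum_{l=0}^{k-1}C^{k-l}\alpha_l+C\sum_{l=1}^{k-1}\alpha_l\alpha_{k-l}.$$
So $\sum_{k\ge1}\alpha_kx^k$ is majorized by the analytic solution of $F=(1+F)\frac{Cx}{1-Cx}+CF^2$, $F(0)=0$. Hence $\alpha_k\le C_1^k$. $\square$

Set $a_-=\sum_{k\le\eta N}N^{-k}a_k$ and $E^{\rm w}=\sum_{k\le\eta N}N^{-k}E_k$, with $\eta$ small. Since $|P_ka_l|\le C^{k+l+1}k!\,l!$, the function $a_-$ is a solution along $\Gamma$ with $E=E^{\rm w}$. Define $\mathbf e_+$ and $a_+$ in the same way at the other well.

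**Lemma 5.** *For any symmetric double well $f_0$, we have $\lambda_1,\lambda_2=E^{\rm w}+O(e^{-\kappa N})$ and $\lambda_3-\lambda_2\ge\kappa/N$. The span $\mathcal E$ of the first two eigenvectors has a basis of unit vectors $u_\pm$ with $u_\pm(P_\mp^f)=0$ and $u_\pm(P_\pm^f)\in\mathbb R_+\ell_\pm^N$. Each $u_\pm$ is negligible away from $P_\pm$, and near $P_\pm$*
$$u_\pm=n_\pm\mathbf e_\pm^N\big(a_\pm+O(e^{-\kappa N})\big).\tag{6}$$
*Here $N^{-d/2}n_\pm$ has an expansion in powers of $N^{-1}$, with positive leading term.*

*Proof.* Cut off $a_-\mathbf e_-^N$ near $P_-$ and apply $\Pi$, obtaining $g_-$. By Hörmander's estimate $\|(1-\Pi)v\|\le C\|\bar\partial v\|$, the projection changes the section by $O(e^{-\kappa N})$.

The section $(T-E^{\rm w})g_-$ is negligible at $P_-$ by Lemma 1, and elsewhere by (1). So $g_-$ is an exponentially accurate quasimode, and $\operatorname{Im}E^{\rm w}$ is exponentially small. Symmetry gives a second, almost orthogonal quasimode $g_+$. Laplace's method expands $n_\pm=\|g_\pm\|^{-1}$.

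The limit of $NE^{\rm w}$ is the simple ground energy of the harmonic oscillator given by the Hessian of $f_0$ [D1]. Since $f\ge\kappa\operatorname{dist}(\cdot,P_\pm^f)^2$, unit sections with $N\int f|u|^2\le C$ are tight after dilation by $\sqrt N$ about the two wells. They therefore have subsequential limits in the sum of two Fock spaces, and inner products are preserved.

Fatou's lemma and the min–max principle show that $\liminf N\lambda_3$ is at least the first excited energy of the oscillator. Hence $\mathcal E$ is exponentially close to the span of $g_\pm$. The remaining claims follow from the bound $\sup|u|\le CN^{d/2}\|u\|_{L^2}$. $\square$

By symmetry, $E:=\langle Tu_-,u_-\rangle=\langle Tu_+,u_+\rangle$. Put $s=\langle u_+,u_-\rangle$. Self-adjointness defines a number $\mathcal T$ by
$$(T-E)u_-=\mathcal T(u_+-su_-),\qquad(T-E)u_+=\overline{\mathcal T}(u_--\bar su_+).\tag{7}$$
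The numbers $s$, $\mathcal T$ and $E-E^{\rm w}$ are exponentially small. Diagonalizing (7) gives
$$\lambda_2-\lambda_1=2\big(|\mathcal T|^2-(\operatorname{Im}\mathcal Ts)^2\big)^{1/2}=2|\mathcal T|(1+O(e^{-\kappa N})).\tag{8}$$

## 5. Sharp decay along the instantons

**Proposition 6.** *For a subcritical contour with weight $\psi$ and height $S'$, we have $\|u_-\|_\psi+|\mathcal T|e^{NS'}\le e^{o(N)}$.*

*Proof.* Call the left side $\mathcal M$, and suppose $\mathcal M\ge e^{\kappa N}$ along a subsequence. Put $U=u_-/\mathcal M$.

Since $\psi\le S'$, equation (7) shows that $[(T-E)U]+\psi<0$ away from $P_+$. By (5), $[U]+\psi<0$ away from $P_\pm$. This also holds at $P_-$, because $\psi(P_-)=0$ and $\mathcal M$ is exponentially large.

Take a ball $B$ about $P_+$ on which $\tau=\mathrm{id}$ and $\psi=S'$. Put $V=e^{NS'}U$, $g=\Pi(1_BV)$ and $\vartheta=\mathcal Te^{NS'}/\mathcal M$. Write $\equiv$ for equality up to $O(e^{-\kappa N})$. Then
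$$g\equiv1_BV,\qquad\Pi(f1_BV)\equiv1_BTV.$$
On $B$, this follows from (3) and (4), since the part of $\Lambda$ over $M\setminus B$ contributes $O(e^{-\kappa N})$. Off $B$, it follows from (1), since $1_BV$ is bounded and is negligible away from $P_+$.

Consequently $(T-E)g\equiv\vartheta u_+$. Pairing with $u_+$ gives $\vartheta\equiv0$. By the spectral gap, $g$ is exponentially close to $\mathcal E$. It is also exponentially small at both points $P^f_\pm$, so $g\equiv0$. Thus $1=\|U\|_\psi+|\vartheta|\equiv0$, a contradiction. $\square$

From now on $\Lambda$ is the calibrating contour. Since $\psi^*=\min_z(c(z,\cdot)-\psi(z))$, we have $-S\le\psi^*\le0$. The flip $(z,y)\mapsto(y,z)$ conjugates $f$ and reverses the orbits of $H$. It turns $\Lambda$ into a calibrating contour from $P_+$ to $P_-$, with weight $\psi^*+S$. So (C1) and Proposition 6 give
$$[u_-]\le-\psi,\qquad[u_+]\le-\psi^*-S,\qquad|\mathcal T|\le e^{-NS+o(N)}.\tag{9}$$

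**Proposition 7.** *Condition (G) holds for every $t_0$. Formula (6) for $u_-$ holds near every point of the $z$-projection of $\gamma_i$. There, for $f_0$, we have $\Phi_-:=-\log|\mathbf e_-|-\psi\ge0$.*

*Proof.* Condition (G) is open in $t_0$ and holds for very negative $t_0$. Suppose it holds for a given $t_0$.

By (7), (9) and Lemma 1, the difference $a=u_-/\mathbf e_-^N-n_-a_-$ is a solution along $\Gamma$. Since $\Phi_-$ is $C^{1,1}$ and vanishes with its gradient on $\Gamma$, we have $[a]\le C\operatorname{dist}(\cdot,\Gamma)^2$. By Lemma 5, $a$ is negligible near $P_-$. By Lemma 3 it is negligible all along $\Gamma$. This proves (6). As $a_0\ne0$, (9) now forces $\Phi_-\ge0$ near $\Gamma$.

Let $\mathbf e$ be a fixed local frame. The inequality $\Phi_-\ge0$, with equality on $\Gamma$, bounds the real Hessian of $\log|\mathbf e_-/\mathbf e|$ from above on $\Gamma$, independently of $t_0$. This function is pluriharmonic, so its Hessian is also bounded from below.

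In the coordinates $(z,\zeta)$ of the frame $\mathbf e$, the tangent spaces of $W_-$ are thus graphs of uniformly bounded matrices. Hence (G) is also closed in $t_0$. $\square$

The same statements hold for $u_+$ along the $y$-projection of $\gamma_i$, with $\Phi_+=-\log|\mathbf e_+|-\psi^*-S$.

## 6. Proof of Theorem 1

Let $\rho_i=\gamma_i(0)$ be the point in (C3). Near it, use the frames $\mathbf e_-(z)$ and $\mathbf e_+(y)$. Then $W_-=\{\phi_z=0\}$, and the stable manifold of $P_+^f$ is $W_+=\{\phi_w=0\}$. Along an instanton, $e^{-\phi}=\langle\mathbf e_-,\mathbf e_+\rangle$ is constant and equals $e^{-\mathcal S_i}$. Define
$$\Psi(\rho,\rho')=\phi(z,w')-\phi(z,w)-\phi(z',w').$$
This function is critical at the points $\rho=\rho'\in W_-\cap W_+$.

**Step 1: nondegeneracy.** Take $f=f_0$, and real coordinates $(t,x)$ as in Lemma 3. Write $\Phi_-=Q_t(x)+O(|x|^3)$, with quadratic forms $Q_t\ge0$. On $\Lambda$,
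$$\operatorname{Re}f=\operatorname{Re}p(z,2\partial\Phi_-)=\partial_t\Phi_-+O(|d\Phi_-|^2).$$
Suppose $Q_0(x)=0$ for some $x\ne0$. Then $dQ_0(x)=0$ and $\partial_tQ_t(x)|_{t=0}=0$. Hence $\operatorname{Re}f(0,\varepsilon x)=O(\varepsilon^3)$, contradicting (C3). So $Q_0$ is positive definite.

Together with (2), this gives, on $\Lambda\times\Lambda$ near $(\rho_i,\rho_i)$,
$$\begin{aligned}\operatorname{Re}\Psi&=-S-\Phi_-(z')-\Phi_+(y)-\big(c(z,y')-\psi(z)-\psi^*(y')\big)\\&\le-S-\kappa\operatorname{dist}(\rho',\gamma_i)^2-\kappa\operatorname{dist}(\rho,\rho')^2.\end{aligned}\tag{10}$$
The first line shows that $\operatorname{Re}\mathcal S_i(f_0)=S$.

The real part of a complex quadratic form cannot be nonpositive on a complex line without vanishing there. So (10) shows that $\Lambda$ is totally real near $\rho_i$, and that $\Psi''$ has complex corank one.

Each $v\in TW_-\cap TW_+$ gives a vector $(v,v)\in\ker\Psi''$. Thus $W_-$ and $W_+$ meet transversally inside $\{f=0\}$. Their intersection persists as a complex curve for $f$ near $f_0$, and gives an instanton $\gamma_i(f)$.

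Move $\Lambda$ near each $\rho_i$ by a diffeomorphism tending smoothly to the identity as $f\to f_0$, so that it contains $\gamma_i(f)$ near $\rho_i$. Call the result $\Lambda_f$. Formula (3) remains exact on $\Lambda_f$, and our exponential bounds change by factors $e^{o(N)}$.

**Step 2: a flux identity.** Choose a cutoff $\chi$ on $\Lambda$, smooth as a function of $z$. It equals $0$ near $P_-$ and each $\gamma_i((-\infty,-\varepsilon])$. It equals $1$ near $P_+$ and each $\gamma_i([\varepsilon,\infty))$. It is monotone along each $\gamma_i$. Transport $\chi$ to $\Lambda_f$, and put
$$(u,v)_\chi=\int_{\Lambda_f}\chi\,\langle u(z),v(y)\rangle\,dV.$$

By (7),
$$(Tu_-,u_+)_\chi-(u_-,Tu_+)_\chi=\mathcal T\big((u_+,u_+)_\chi-(u_-,u_-)_\chi\big).$$
By (9), the two integrands on the right have exponential rates at most $[u_+](z)+\psi(z)-S$ and $[u_-](y)+\psi^*(y)$. These are negative away from $P_+$ and $P_-$ respectively. The right side is therefore $\mathcal T(1+O(e^{-\kappa N}))$.

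Set $\mathcal K=\overline{u_+(y)}K(z,y')u_-(z')e^{-N\phi(\rho)-N\phi(\rho')}dV\,dV'$, and let primes denote evaluation at $\rho'$. Formula (3) and its adjoint give
$$\iint\chi f'\mathcal K=(Tu_-,u_+)_\chi,\qquad\iint\chi'f\mathcal K=(u_-,Tu_+)_\chi,\qquad\iint\chi f\mathcal K=\iint\chi'f'\mathcal K.$$
Hence
$$\mathcal T(1+O(e^{-\kappa N}))=\iint_{\Lambda_f\times\Lambda_f}(\chi-\chi')(f+f')\,\mathcal K.\tag{11}$$

**Step 3: localization.** By (4), (5), (9) and (C2), $e^{NS}\mathcal K$ is negligible except where $\rho=\rho'$ lies on an instanton or at a well. Near those points $\chi-\chi'$ vanishes, except along $\gamma_i([-\varepsilon,\varepsilon])$.

We may therefore insert fixed smooth cutoffs near the points $(\rho_i,\rho_i)$. We then replace $K$ and $u_\pm$ by (1) and (6), using Proposition 7 and (10). The error is $O(e^{-N(S+\kappa)})$, uniformly for $f$ near $f_0$ by the diagonal argument of §3.

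We are left with the sum of the integrals
$$I_i=N^{2d}\iint(\chi-\chi')(f+f')\,\mathcal A\,e^{N\Psi}\,dV\,dV'.$$
The amplitude $\mathcal A$ is compactly supported and has an expansion in $N^{-1}$. Its leading term does not vanish at $\rho=\rho'\in\gamma_i(f)([-\varepsilon,\varepsilon])$.

**Step 4: stationary phase.** Since $f$ vanishes on $W_-$ and on $W_+$, we can write $f=k_-\cdot\phi_z=k_+\cdot\phi_w$ with holomorphic $k_\pm$. On the instanton, $H=(k_-,-k_+)$. The vector field
$$\Xi=-k_-(\rho')\cdot\partial_{z'}-k_+(\rho)\cdot\partial_w$$
satisfies $\Xi\Psi=f+f'$. By total reality, it acts as a complex vector field on $\Lambda_f\times\Lambda_f$. On the critical curve, $\Xi(\chi-\chi')=H\chi$.

Integrate by parts with $\Xi$. This replaces the amplitude by $N^{-1}$ times one that equals $-(H\chi)\mathcal A$ on the critical curve. By (10), stationary phase [Hö, Theorem 7.7.5] applies in the $4d-1$ transverse variables, uniformly for $f$ near $f_0$. We obtain
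$$I_i\sim N^{-1/2}e^{-N\mathcal S_i}\sum_kA_{i,k}N^{-k},\qquad A_{i,0}=-\int\mathcal D_i(t)\,d\chi(\gamma_i(f)(t)).$$

The Gaussian factor $\mathcal D_i$ is continuous and nowhere zero. For small $\varepsilon$, its average $-A_{i,0}$ is therefore nonzero. Finally, shrink the neighbourhood of $f_0$ so that $\operatorname{Re}\mathcal S_i<S+\kappa/2$. The exponential errors are then absorbed in the expansions, and (8) completes the proof. $\square$

## 7. Proof of Theorem 2

We work in analytic Darboux coordinates, extended holomorphically. Define $H_G$ by $\iota_{H_G}\omega=dG$, so that $H=iH_f$.

**Lemma 8.** *Let $G$ be real, supported in a fixed compact subset of the chart, and small in $C^{1,1}$. Then $\Lambda_G=\{\rho+iH_G(\rho)\}$, completed by $M$ outside the chart, is a contour. Its weight depends continuously on $G\in C^1$, has the same critical points as $G$, and equals $G$ at those points.*

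*Proof.* The one-forms $d_zc$ and $\omega(\operatorname{Im}\rho,d\operatorname{Re}\rho)$ vanish on $M$, and both have differential $\operatorname{Im}\omega$. Their difference is thus $dk$, with $k|_M=0$. The second form restricts to $dG$ on $\Lambda_G$.

Now $\Lambda_G$ is the graph of a map $\tau$ that is Lipschitz-close to the identity. The function $\psi=G+k$ on $\Lambda_G$, read as a function of $z$, satisfies $d\psi=d_zc(z,\tau z)$. So $\psi$ is small in $C^{1,1}$.

Hence $c(\cdot,y)-\psi$ is uniformly convex on a fixed ball about $y$, is critical at $\tau^{-1}y$, and exceeds its critical value by a fixed amount outside the ball. Taking its minimum as $\psi^*(y)$ gives (2). The critical points of $\psi$, like those of $G$, are the points of $\Lambda_G\cap M$. $\square$

**Normal form.** Choose coordinates $(x,q)$, $q=(\xi,Y)$, with $\omega=dx\wedge d\xi+\omega_Y$, such that $\partial_x$ spans the kernel of the Hessian of $f_*$. For $f$ near $f_*$, the function $f(x,\cdot)$ has a nondegenerate minimum at a point $(\xi_0(x),Y_0(x))$. The symplectic map
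$$(x,\xi,Y)\mapsto\big(x,\ \xi+\xi_0(x)-\omega_Y(Y_0'(x),Y),\ Y+Y_0(x)\big)$$
straightens this curve of minima. After translating $x$, the wells are $(\pm\delta,0)$ and
$$f=(\delta^2-x^2)^2W(x)+F(x,q),\qquad W\ge\kappa,\qquad\kappa|q|^2\le F\le C|q|^2$$
at real points. All data are uniformly analytic, and $\delta\to0$ as $f\to f_*$. Let $Q$ be the quadratic part of $F(0,\cdot)$.

**The instanton.** Put $x=\delta\tanh s$, $q=(\delta^2-x^2)p$ and $F=(\delta^2-x^2)^2\hat F(x,p)$. For $|\operatorname{Im}s|<1$ and bounded $p$, we have $\hat F=Q(p)+O(\delta)$. With $\mathcal J$ the standard symplectic matrix, the equations of motion at zero energy are
$$W+\hat F=0,\qquad\dot s=i\delta\,\partial_{p_\xi}\hat F,\qquad\dot p_Y=i\mathcal J\partial_{p_Y}\hat F+2ix\,p_Y\,\partial_{p_\xi}\hat F.$$

Let $p^0$ be the real vector with $\partial_YQ(p^0)=0$, $Q(p^0)=W(0)$ and $p^0_\xi>0$. Then $k=\partial_\xi Q(p^0)>0$. Put $v=p_Y+ip^0_Y$. Near $-ip^0$, the first equation gives $p_\xi=-ip^0_\xi+O(\delta+|v|^2)$. The other two give
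$$\delta\,\frac{dv}{ds}=Bv+R(x,v),\qquad B=ik^{-1}\mathcal JQ_{YY}.$$
Here $R$ is holomorphic, $R=O(\delta+|v|^2)$, $\partial_vR=O(\delta+|v|)$ and $\partial_xR=O(1)$. For $d=1$ there is no variable $v$.

The eigenvalues of $B$ are real and nonzero. So $\delta\partial_s-B$ is inverted by horizontal convolution with a kernel $O(\delta^{-1}e^{-\kappa|s|/\delta})$. The contraction principle gives a holomorphic solution $v=O(\delta)$ in the strip. Applying the same inverse to the differentiated equation gives $v'=O(\delta e^{-2|\operatorname{Re}s|})$ in a smaller strip.

It follows that $\dot s=\delta k(1+\epsilon(s))$, where $\epsilon=O(\delta)$ and $\epsilon'=O(\delta e^{-2|\operatorname{Re}s|})$. The limits $\epsilon(\pm\infty)$ are real. Indeed, the curve reaches each well along a limiting direction, which is an eigenvector of the linearization of $H$ with eigenvalue $\mp2\delta k(1+\epsilon(\pm\infty))$.

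Thus $\operatorname{Im}\epsilon=O(\delta e^{-2|\operatorname{Re}s|})$, and the real-time orbit through $s=0$ stays in $|\operatorname{Im}s|\le C\delta$. It is an instanton $\gamma$.

Parametrize $\gamma$ by the real part of its first coordinate, now called $x\in(-\delta,\delta)$, and put $D=\delta^2-x^2$. Write $g=\mathcal O(m)$ if $(\delta^{-1}D\partial_x)^lg=O(m)$ for every $l$. The estimates above and Cauchy's inequalities in $s$ give
$$\operatorname{Re}\gamma=(x,r(x)),\qquad r=\mathcal O(\delta D),\qquad\operatorname{Im}\gamma=\big(\mathcal O(D),\,-Dp^0+\mathcal O(\delta D)\big).$$

**The contour.** Let $(\lambda_x,\lambda_q)$ be the covector $\omega(\operatorname{Im}\gamma,\cdot)$. Define $a$ by $a(-\delta)=0$ and
$$a'=\lambda_x+\lambda_q\cdot r'=D\,(p^0_\xi+\mathcal O(\delta)).$$
Put $S=a(\delta)$. Take a cutoff $\chi_1$ that equals $1$ near $0$ and has small fixed support. For $|x|<\delta$ set
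$$G=a(x)+\lambda_q(x)\cdot(q-r(x))\ \chi_1\Big(\frac{\delta\,(q-r(x))}{D}\Big).$$
Put $G=0$ for $x\le-\delta$ and $G=S$ for $x\ge\delta$. Then $\gamma\subset\Lambda_G$, and for $|x|<\delta$
$$|\nabla G|\le CD,\qquad|\nabla^2G|\le C\delta,\qquad|\nabla^3G|\le\frac{C\delta^2}D,\qquad\min(G,S-G)\ge\frac{\kappa D^2}\delta.\tag{12}$$

Multiply $G$ by a fixed cutoff $0\le\chi_0\le1$ that equals $1$ near the minimum of $f_*$. Where $\chi_0\ne1$ we have $f\ge\kappa$, so this creates no zeros of $f$ on the contour. By Lemma 8 we obtain a contour from $P_-$ to $P_+$ of height $S$.

**Positivity.** For $0\le\theta\le1$ put $R_\theta(\rho)=\operatorname{Re}f(\rho+i\theta H_G(\rho))$. Where $|x|\ge\delta$, we have $R_\theta=f$. So let $|x|<\delta$.

Since $\operatorname{Re}f(\rho+iv)-f(\rho)=O(|v|^2)$, we have $R_\theta\ge\kappa|q-r|^2$ wherever $|q-r|\ge C_1D$, for a large constant $C_1$.

In the region $|q-r|\le C_1D$, (12) gives $\partial_q^2(R_1-f)=O(\delta^2)$. So $R_1$ is uniformly convex in $q$. It vanishes at $q=r$. Its gradient vanishes there too, because $d\operatorname{Re}f=\operatorname{Im}\omega(H,\cdot)$, the field $H$ is tangent to $\Lambda_G$ along $\gamma$, and $\operatorname{Im}\omega|_{\Lambda_G}=0$. Hence $R_1\ge\kappa|q-r|^2$. This proves (C2) and (C3).

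In the same region, the $q$ component of $H_G$ is $-Dp^0+O(\delta D)$. Therefore
$$\partial_\theta R_\theta=-\theta f''(\rho)[H_G,H_G]+O(\theta^3D^4)=-2\theta D^2\,(W(0)+O(\delta)).$$
So for $\theta<1$, we have $R_\theta>0$ away from the wells.

Choose functions $h_\varepsilon$ on $[0,S]$ with the following properties:

- $h_\varepsilon(0)=0$ and $0\le h_\varepsilon'<1$;
- $h'_\varepsilon=0$ near the endpoints, and $h_\varepsilon'\to1$ locally uniformly inside;
- $|h_\varepsilon''(g)|\le C/\min(g,S-g)$.

By (12), the functions $\chi_0h_\varepsilon(G)$ are $O(\delta)$ in $C^{1,1}$ and converge to $\chi_0G$ in $C^1$. Their contours are subcritical, since $H_{h_\varepsilon(G)}=h'_\varepsilon(G)H_G$. This proves (C1), and Theorem 1 gives the expansion. $\square$

## 8. Proof of Theorem 3

**Contours.** On one sphere, consider the graph
$$z=e^{s+\beta(s)+i\theta},\qquad y=e^{s-\beta(s)+i\theta}.$$
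Here $\beta(\cdot)\ge0$ is either constant, or smooth and compactly supported with $|\beta'|\le\frac12$. This defines a diffeomorphism $\tau$ fixing the poles. On its graph,
$$d_zc_0=\Big(\frac{|z|^2}{1+|z|^2}-\frac{|zy|}{1+|zy|}\Big)\,d\log|z|=d\psi,$$
where $\psi$ is nondecreasing in $|z|$ and $\psi(0)=0$.

The map $y\mapsto d_zc_0(z,y)$ is injective and nonsingular away from the antipode of $z$, as one sees at $z=0$. So $c_0(\cdot,y)-\psi$ has the single critical point $\tau^{-1}y$, which is nondegenerate. Since $c_0=+\infty$ at the antipode, this point is the global minimum.

By compactness, products of these graphs satisfy (2) for large $c_*$. For constant $\beta$, each factor has weight $\frac12\log\frac{1+|z|^2}{1+e^{-2\beta}|z|^2}$, so the total height is $d\beta$.

**Calibration.** Put $a_\pm=(a\pm b)/2>0$, so that $a_++a_-\cosh2\beta=1$. With $\beta_i=\beta(s_i)$, the real part of $1-Z_iZ_j-aX_iX_j-bY_iY_j$ on the contour is
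$$\frac{\cosh(s_i-s_j)-a_+\cosh(\beta_i-\beta_j)\cos(\theta_i-\theta_j)-a_-\cosh(\beta_i+\beta_j)\cos(\theta_i+\theta_j)}{\cosh s_i\,\cosh s_j}.\tag{13}$$

First take compactly supported functions $\beta_\varepsilon\le\beta-\varepsilon$ that tend pointwise to $\beta$. Since $|\beta_i-\beta_j|\le|s_i-s_j|$, expression (13) is at least $\kappa_\varepsilon(1-Z_iZ_j)$, where $Z_i=-\tanh s_i$. The graph is connected, so these contours are subcritical. Their weights converge uniformly by dominated convergence. This proves (C1).

Now take the constant $\beta$. Let $(\mathsf x_i,\mathsf y_i,\mathsf z_i)$ be the real unit vector with stereographic coordinate $e^{s_i+i\theta_i}$. Then (13) equals
$$\tfrac12(\mathsf x_i-\mathsf x_j)^2+\tfrac12(\mathsf z_i-\mathsf z_j)^2+\tfrac12(\mathsf y_i^2+\mathsf y_j^2)-(a+b-1)\,\mathsf y_i\mathsf y_j.$$
We have $|a+b-1|<1$. So $\operatorname{Re}f_0$ vanishes exactly on the circle where all these vectors coincide and $\mathsf y=0$, and it is transversally nondegenerate there. On that circle $f_0$ is real.

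Because the row sums are constant, $H$ preserves the set where all spins coincide. There
$$f_0=dJ\,\frac{4(1-a_+)zw-2a_-(z^2+w^2)}{(1+zw)^2}.$$
On $z=e^{2\beta}w$ we get $\dot z/z=\dot w/w=4Ja_-\sinh2\beta>0$. The two half-circles are thus instantons, which proves (C2) and (C3).

**Interference.** Lift $\sigma$ to an involution of $L$, and take $\ell_+=\sigma\ell_-$. Then $u_+=\sigma u_-$, so $\mathcal T$ is real. It is also continuous in $h$.

The map $(z,y)\mapsto(\sigma y,\sigma z)$, combined with reversal of time, exchanges the two complex instanton curves. The flip replaces parallel transport by its adjoint. Hence $\mathcal S_2=\overline{\mathcal S_1}$.

Instantons are critical points of $\mathcal S+\int f\,dt$. The first variation formula gives
$$\partial_h\mathcal S_1=\int_{\gamma_1}\sum_j\big(Y_j-Y_j(P_-^f)\big)\,dt.$$
At $g=h=0$ this equals $\pm i\pi d/(8Ja_-\cosh\beta)$. Since $2a_-\cosh\beta=\sqrt{(a-b)(1-b)}$, this is the stated value. By continuity, $\partial_h\operatorname{Im}\mathcal S_1\ne0$ nearby.

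Reality of $\mathcal T$ gives $\operatorname{Im}\big[(A_{1,0}-\overline{A_{2,0}})e^{-iN\operatorname{Im}\mathcal S}\big]=O(1/N)$, uniformly in $h$. As $\operatorname{Im}\mathcal S$ is strictly monotone in $h$, this forces $A_{2,0}=\overline{A_{1,0}}$. Thus
$$N^{1/2}e^{N\operatorname{Re}\mathcal S}\,\mathcal T=2|A|\cos(N\operatorname{Im}\mathcal S-\arg A)+O(1/N).$$
This real continuous function changes sign within $o(1/N)$ of each zero of the cosine. By (8), $\lambda_1=\lambda_2$ wherever it vanishes. $\square$

## 9. Proof of Theorem 4

The idea of obtaining lower bounds from analytic dependence on a parameter is borrowed from [FSW]. Here the main point is to continue $(\lambda_2-\lambda_1)^2$ to a complex neighbourhood of $I'$ that does not depend on $N$.

Fix $\mu_0\in I$. For complex $\mu$ near $\mu_0$, the wells continue to critical points $P_\pm(\mu)\in\mathcal U$, with critical value $0$. Let $\mathcal C$ be a small circle about the ground energy of the harmonic oscillator at $\mu_0$.

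*Claim: for $\mu$ in a fixed disc about $\mu_0$ and large $N$, the operator $NT_N(f_\mu)$ has no eigenvalue on $\mathcal C$.*

Otherwise there are sequences $\mu\to\mu_0$ and $N\to\infty$ with $NTu=\lambda u$, $u\ne0$ and $\lambda\to\lambda_\infty\in\mathcal C$. Apply Lemma 8 near each well, with cut-off linear functions $G$. This gives contours through $P_\pm(\mu)$ that converge smoothly to $M$. On them $|f_\mu|\ge\kappa r^2$ and $|df_\mu|\le Cr$, where $r$ is the distance to the two critical points.

Normalize $\|u\|_\psi=1$. By (3) and (4),
$$e^{N\psi(z)}\,|Tu(z)-f_\mu(z,\tau z)u(z)|\le C(rN^{-1/2}+N^{-1}).$$
At a maximum of $e^{N\psi}|u|$, we therefore have $r=O(N^{-1/2})$.

Dilate by $\sqrt N$ about the corresponding critical point, in an adapted frame. A subsequence converges to an entire function $v\ne0$ with $|v|\le e^{|z|^2/2}$. Dominated convergence in (3) shows that $v$ solves the oscillator equation with eigenvalue $\lambda_\infty$.

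Since $\lambda_\infty$ is not in the oscillator's spectrum, $v$ is orthogonal to every eigenfunction. But $v$ is the Bargmann transform of a tempered distribution, and the eigenfunctions span a dense subspace of Schwartz space. So $v=0$. This contradiction proves the claim.

The Riesz projection for $\mathcal C$ is thus holomorphic on the disc. It has rank two, by Lemma 5. The discriminant of $T$ on its range is a holomorphic extension of $(\lambda_2-\lambda_1)^2$, of modulus at most $1$.

Let $\mu_*$ be the calibrated parameter. These extensions glue to a function $\Delta_N$ on a fixed connected complex neighbourhood of $I'\cup\{\mu_*\}$. By Theorem 1, $|\Delta_N(\mu_*)|\ge e^{-CN}$.

The subharmonic functions $N^{-1}\log|\Delta_N|$ are nonpositive and bounded below at $\mu_*$. They therefore form a relatively compact family in $L^1_{\rm loc}$, and their Riesz masses are locally bounded. This bounds the number of zeros by $CN$. Cartan's minimum modulus lemma then gives
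$$\big|\{\mu\in I':N^{-1}\log|\Delta_N(\mu)|<-2R\}\big|\le Ce^{-\kappa R}.\qquad\square$$
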